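# The optimal exponent for the homological torsion of semi-algebraic sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a semi-algebraic subset of $\mathbb R^n$, defined by polynomials whose degrees add up to $D$, is a homotopy retract of a simplicial complex with at most $CD^n(\log D)^C$ simplices, where $C$ depends only on $n$. The logarithm of the order of the torsion in its integral homology therefore obeys the Oleinik–Petrovsky–Thom–Milnor bound, up to a power of $\log D$. The exponent $n$ is optimal for every $n\ge4$. The exponents known before grew at least exponentially with $n$.

## Index of notations

| Symbol | Meaning |
|---|---|
| $C,\ c$ | positive constants depending only on $n$, which may change from line to line |
| $u\cdot v$ | the bilinear product $\sum u_iv_i$ |
| $\angle(u,v)$ | the angle in $[0,\pi/2]$ between the complex lines spanned by $u$ and $v$ |
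| $\omega_G$ | the pull-back $dd^c\log\lvert G\rvert^2$ of the Fubini–Study form, normalized so that a line has area $1$ |
| $\ell_\theta$ | the vector $(1,\theta_2,\dots,\theta_k)$ |
| $\operatorname{Tors}H_*(S)$ | the torsion subgroup of $\bigoplus_iH_i(S;\mathbb Z)$ |

# Introduction

## Betti numbers and torsion

Say that $S\subseteq\mathbb R^n$ has **degree at most $D$** if it is given by a Boolean combination of sign conditions on polynomials whose degrees add up to at most $D$. A set defined by $s$ polynomials of degree $d$ has degree at most $sd$. The zero set of any number of polynomials of degree $d$ has degree at most $2d$.

For fixed $n$, the Betti numbers of such a set are $O(D^n)$. This goes back to Oleinik and Petrovsky, Thom and Milnor [OP, Th, Mi]; see [GV] for arbitrary formulas. The proof counts the critical points of a Morse function. It also bounds the number of generators of $\operatorname{Tors}H_*(S)$, but says nothing about their orders. These depend on the Morse differential, hence on gradient trajectories, which are not semi-algebraic. Kweon and Venkatesh [KV, §2] point out this obstacle and raise the problem of closing the resulting gap between the bounds for torsion and for Betti numbers. Degree bounds for invariants finer than Betti numbers were already considered by Gromov [Gr].

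The known estimates come from cell decompositions. Cylindrical decomposition [BPR] gives
$$\log|\operatorname{Tors}H_*(S)|\le D^{2^{O(n)}},$$
and an explicit bound of this type appears in [KV, Theorem 5]. The simplicial replacement of Basu and Karisani [BK] gives $D^{n^{O(i)}}$ for the $i$-th homology group.

> **Aim of the paper.** *We determine the exponent of $D$ in the growth of $\log|\operatorname{Tors}H_*(S)|$. It is $n$, as for the Betti numbers.*

## Overview of the results

**Theorem A (Small dominating complexes).** *Let $S\subseteq\mathbb R^n$ be semi-algebraic of degree at most $D$, with $D\ge3$. There are a simplicial complex $K$ of dimension at most $n$, with at most $CD^n(\log D)^C$ simplices, and maps $S\to K\to S$ whose composition is homotopic to the identity.*

**Theorem B (Torsion).** *Every such $S$ satisfies*
$$\log|\operatorname{Tors}H_*(S)|\le CD^n(\log D)^C .$$
*If $n\ge4$ and $D$ is large, some such $S$ satisfies $\log|\operatorname{Tors}H_*(S)|\ge cD^n$.*

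For $n\le3$ there is no torsion, by Alexander duality.

Section 1 gathers preliminary facts. Section 2 proves two **volume estimates**. The first spreads a measure evenly over a projective space. The second bounds the volume of a neighbourhood of the diagonal in a product.

Section 3 is the core of the paper. We embed a real variety by polynomials of somewhat larger degree, and show that **few small balls are homotopically essential**. To contract a ball, we slide it onto a hypersurface and use induction on the dimension. The slide is a branch of an algebraic correspondence of very large degree, but it is short. Only the part of the correspondence near the diagonal matters, and Section 2 controls that part. Degrees therefore grow by a logarithmic factor at each step, whereas elimination would square them.

Section 4 turns this into a sequence of **covers** and takes for $K$ the nerve of the last one.

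## Remarks on the scope of the results

Theorem A gives a homotopy retraction. We obtain neither a triangulation nor a homotopy equivalence. We do not know whether the logarithmic factor is necessary, and we do not estimate $C$ in terms of $n$. The proof is not algorithmic.

# 1. Preliminaries

This section describes the varieties on which the induction runs and records four lemmas. All varieties are complex and have dimension at most $2n$.

## 1.1 Angles and volumes

The angle $\angle$ is a metric on projective space, and
$$\cos\angle(u\otimes v,u'\otimes v')=\cos\angle(u,u')\,\cos\angle(v,v').$$
In particular, the angle between two tensor products is at least the angle between corresponding factors.

A nonzero vector $G$ of rational functions on an irreducible variety $X$ defines a rational map to a projective space. We integrate the forms $\omega_G$ over a Zariski open set where they are smooth. Equivalently, we integrate over a smooth projective model of $X$ on which the maps are morphisms. If $X\subseteq\mathbb C^n$ has dimension $k$ and $G_i$ consists of polynomials of degree at most $m_i$, Bézout's inequality gives
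$$\int_X\omega_{G_1}\wedge\dots\wedge\omega_{G_k}\le m_1\cdots m_k\deg X.\tag{1}$$

**Lemma 1.1 (Packing).** *Let $\Psi$ be a generically finite rational map from an irreducible variety $W$ of dimension $k$ to a projective space. Let $u_1,\dots,u_N$ lie in the closure of its image and have mutual angles at least $1/2$. Then $N\le C\int_O\omega_\Psi^k$, where $O$ is the set of $w$ with $\angle(\Psi(w),u_i)<1/10$ for some $i$.*

**Proof.** The balls of radius $1/10$ about the $u_i$ are disjoint. By Lelong's inequality [De], applied in the affine chart centred at $u_i$, the closure of the image has volume at least $c$ in each ball. This constant does not depend on the dimension of the target. $\square$

## 1.2 Patches

**Definition 1.2 (Patch).** A *patch* of dimension $k$ and complexity $\delta\ge3$ consists of an irreducible $k$-dimensional variety $X\subseteq\mathbb C^n$ and a real polynomial $P$ of degree at most $\delta$, such that:

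- some real polynomials $f_1,\dots,f_{n-k}$ of degree at most $\delta$ vanish on $X$ and have independent differentials at each point of $X\setminus\{P=0\}$;
- the set $X^\circ=\{x\in X\cap\mathbb R^n: P(x)\ne0\}$ is not empty.

Then $\deg X\le\delta^n$, and $X^\circ$ is a real $k$-manifold whose nonempty open subsets are Zariski dense in $X$.

An *admissible map of degree $m\ge1$* is a vector of real polynomials of degree at most $m$ whose restrictions to $X$ form a basis of the restrictions of all polynomials of degree at most $m$. Such a map embeds $X$ in a projective space.

The next lemma is a simple case of results of Sombra [Som] and of Chardin and Philippon [CP].

**Lemma 1.3 (Hilbert function).** *If $m\ge2n\delta$, an admissible map of degree $m$ has at least $c\,m^k\deg X$ entries.*

**Proof.** Choose affine coordinates $(u,z)\in\mathbb C^k\times\mathbb C^{n-k}$ such that $\{u=0\}$ meets $X$ transversally in $\deg X$ points, none of them a zero of $P$. For each such point $(0,p)$ write $f_i(0,z)=\sum_j(z_j-p_j)a_{ij}(z)$ with $\deg a_{ij}<\delta$. Then $b_p=\det(a_{ij})$ has degree at most $n\delta$, is nonzero at $p$, and vanishes at the other points.

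Evaluating on the sheets of $X$ over a neighbourhood of $u=0$ shows that the $b_p$ are linearly independent over $\mathbb C[u]$. Multiply them by the monomials in $u$ of degree at most $m/2$. $\square$

## 1.3 Two facts about projections

**Lemma 1.4 (Transversality).** *Let $Y\subseteq\mathbb C^k$ be a hypersurface of degree at most $d$ with $0\notin Y$. For $\theta\in[0,1]^{k-1}$ outside a set of measure $1/100$, every point of $Y\cap\mathbb C\ell_\theta$ is a smooth point of $Y$, and a conormal vector $\xi$ there satisfies $|\xi\cdot\ell_\theta|\ge c\,d^{-3}|\xi|$.*

**Proof.** Let $Q$ be a reduced equation of $Y$. The polynomial $Q(t\ell_\theta)$ is squarefree in $t$ over $\mathbb C(\theta)$. So the product of its leading coefficient and its discriminant is a nonzero polynomial in $\theta$, of degree at most $Cd^2$. By Fubini's theorem, for $\theta$ outside a set of measure $1/100$, this product has no zero on the complex disc of radius $cd^{-2}$ about $\theta$ in any coordinate direction.

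On such a disc, each root $t$ is holomorphic and nonzero. If it is not constant, it takes each value at most $d$ times, so the image of $\log t$ contains no disc of radius $2\pi(d+1)$. Bloch's theorem gives $|\partial\log t/\partial\theta_j|\le Cd^3$ at the centre.

Differentiating $Q(t\ell_\theta)=0$ gives $\xi_j=-(\xi\cdot\ell_\theta)\,\partial\log t/\partial\theta_j$ for $j\ge2$. Since $\xi_1=\xi\cdot\ell_\theta-\sum_{j\ge2}\theta_j\xi_j$, the lemma follows. $\square$

**Lemma 1.5 (Lifting).** *Let $f:W\to B$ be a surjective morphism of irreducible projective varieties, and let $E$ be a connected set of smooth points of $B$. Then each connected component of $f^{-1}(E)$ maps onto $E$.*

**Proof.** By Stein factorization we may assume that $f$ is finite. Then $f^{-1}(E)\to E$ is open and closed, so each nonempty clopen subset of $f^{-1}(E)$ maps onto $E$. The fibres have bounded cardinality. Hence there are finitely many components, and each is clopen. $\square$

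# 2. Volume estimates

We first construct maps under which a given measure has little mass in every ball. We then show how such a bound controls volumes near the diagonal of a product.

## 2.1 Equidistribution

Part (a) below is a form of the balancing argument of Bourguignon, Li and Yau [BLY] and Forster [Fo]. In part (b) the measure depends on the map being constructed, and we allow this map to have base points.

**Lemma 2.1 (Equidistribution).** *Let $(X,P)$ be a patch of dimension $k$ and complexity $\delta$.*

(a) *Let $\nu$ be a probability measure on $X$ that vanishes on proper subvarieties, and let $m\ge2n\delta$. There is an admissible $G$ of degree $m$ such that, for every $u\ne0$,*
$$\nu\{x:\angle(G(x),u)\le1\}\le C/(m^k\deg X).$$

(b) *Let $G$ be admissible of degree $r\delta$. There is a generically injective map $g$ on $X$, given by at most $\delta^C$ real polynomials of degree at most $C\delta$, such that for every $u$ in the closure of its image,*
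$$\int_{\angle(g,u)\le1}(\omega_g+\omega_G/r)^k\le C.$$

**Proof.** In case (b) put $m=2n\delta$. Fix an admissible map $e$ of degree $m$, with $h$ entries. Let $\mathcal A$ be the compact convex set of real symmetric $h\times h$ matrices with $0\le A\le I$. For $A\ne0$, the vector $Ae$ does not vanish identically on $X$. Define a measure $\mu_A$ on $\{Ae\neq0\}$ by
$$\mu_A=\nu\ \text{ in case (a)},\qquad \mu_A=(\omega_{(1,x)}+\omega_{Ae}+\omega_G/r)^k\ \text{ in case (b)}.$$
Its mass is at most $v$, where $v=1$ in case (a) and, by (1), $v=C\delta^k\deg X$ in case (b).

Let $\chi_j$ be continuous functions that vanish near $0$ and increase with $j$ to the indicator function of $(0,\infty)$. Set $M_j(0)=0$ and
$$M_j(A)=\operatorname{Re}\int\chi_j\Big(\frac{|Ae|}{|e|}\Big)\frac{(Ae)(Ae)^*}{|Ae|^2}\,d\mu_A .$$
Because of the cut-off, $M_j$ is continuous on $\mathcal A$.

Put $R(A)=M_j(A)-(2v/h)I$. Apply Brouwer's theorem to the map sending $A$ to the point of $\mathcal A$ nearest to $A-R(A)$. A fixed point $A_j$ minimizes $A\mapsto\operatorname{tr}(R(A_j)A)$ on $\mathcal A$. Hence $A_j$ is zero on the positive eigenspaces of $R(A_j)$ and is the identity on the negative ones.

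Since $\ker A_j\subseteq\ker M_j(A_j)$, there is no positive eigenvalue, so $M_j(A_j)\le(2v/h)I$. Since $\operatorname{tr}R(A_j)<0$, there is a negative eigenvalue, so $\|A_j\|=1$.

Let $A\ne0$ be a limit point of the $A_j$. For $i\le j$ we have $M_i(A_j)\le M_j(A_j)$, so $M_i(A)\le(2v/h)I$ for all $i$. Letting $i\to\infty$ and separating the real and imaginary parts of $u$, we get
$$\int\cos^2\angle(Ae,u)\,d\mu_A\le4v/h\qquad\text{for all }u\ne0.$$

Now use Lemma 1.3. In case (b) take $g=(1,x)\otimes Ae$. In case (a) take $G=(A+\varepsilon I)e$, which works for small $\varepsilon>0$ by dominated convergence. $\square$

## 2.2 Volume near the diagonal

The next estimate is of Chern–Levine–Nirenberg type; see [De]. What matters is that the total volume of $X$ does not appear in it.

**Lemma 2.2 (Diagonal estimate).** *Let $X$ and $Z$ be smooth projective varieties of dimensions $k$ and $l$, with morphisms to the same projective space, both denoted by $g$. Let $\alpha\ge\omega_g$ and $\beta\ge\omega_g$ be smooth closed $(1,1)$-forms on $X$ and $Z$ respectively. On $X\times Z$ put*
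$$\gamma(x,y)=\angle(g(x),g(y)),\qquad\rho=\log\sin^2\gamma.$$
*Let $b$ be smooth on $\{\gamma>0\}$, with $|b|\le L$ for some $L\ge1$. Assume that $\psi=\alpha+\beta+dd^c(\rho+b)$ is semipositive there. Then*
$$\int_{0<\gamma<1/2}\psi^{k+l}\le CL^{k+l}\Big(\sup_{y\in Z}\int_{\gamma(\cdot,y)\le1}\alpha^k\Big)\int_Z\beta^l .$$

**Proof.** On $\{\gamma>0\}$, the form $\omega_g(x)+\omega_g(y)+dd^c\rho$ is the pull-back of the Fubini–Study form by $g(x)\wedge g(y)$. Hence $\alpha+\beta+dd^c\rho\ge0$.

Let $\rho_0$ and $\rho_1$ be the values of $\rho$ at $\gamma=1/2$ and $\gamma=1$. Let $\lambda$ be the affine function with
$$\lambda(\rho_0)=\rho_0-L-1,\qquad\lambda(\rho_1)=\rho_1+L+1.$$
Its slope $\kappa$ lies between $1$ and $CL$. Put $\Theta=\kappa(\alpha+\beta)$.

For large $T$, let $w$ be the regularized maximum [De, I.5.18] of $\rho+b$, $\lambda(\rho)$ and $-T$, chosen so as to ignore any argument that is smaller than another by at least $1$. Then $w$ is smooth on $X\times Z$ and $\Theta+dd^cw\ge0$. Moreover, $w=\rho+b$ where $L+1-T<\rho<\rho_0$, and $w=\lambda(\rho)$ where $\gamma\ge1$.

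Fix a smooth function $\chi$ that is constant below $\rho_0$ and is the identity above $\rho_1$. Put $w'=\lambda(\chi(\rho))$. The function $\chi(\rho)$ comes from a smooth unitarily invariant function on a product of two projective spaces. Two points with a tangent vector at each lie in a $\mathbb P^3$, so its derivatives are bounded independently of the dimension. Thus $-C\Theta\le dd^cw'\le C\Theta$.

Since $w=w'$ where $\gamma\ge1$, Stokes' theorem gives
$$\int_{L+1-T<\rho<\rho_0}\psi^{k+l}\le\int_{\gamma\le1}(\Theta+dd^cw)^{k+l}=\int_{\gamma\le1}(\Theta+dd^cw')^{k+l}\le C\int_{\gamma\le1}\Theta^{k+l}.$$
Let $T\to\infty$, and note that $\Theta^{k+l}=\kappa^{k+l}\binom{k+l}{k}\alpha^k\wedge\beta^l$. $\square$

# 3. Contracting small balls

In this section $(X,P)$ is a patch of dimension $k$ and complexity $\delta$, and $L=\log\delta$. We bound the number of separated small balls that cannot be contracted in $X^\circ$.

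**Definition 3.1 (Good points).** Let $G$ be admissible and $x\in X^\circ$. Let $E_G(x)$ be the connected component of $x$ in
$$\{x'\in X^\circ:\angle(G(x'),G(x))<1/4\}.$$
The point $x$ is *good* for $G$ if $E_G(x)$ is relatively compact in $X^\circ$ and the inclusion $E_G(x)\to X^\circ$ is null-homotopic. Otherwise it is *bad*.

**Theorem 3.2 (Few bad balls).** *Let $G$ be admissible of degree $r\delta$, where $r\ge2n$ is an integer. If $x_1,\dots,x_N$ are bad and the $G(x_i)$ have mutual angles at least $1$, then*
$$N\le CL^C\,r^{k-1/2}\,\delta^k\deg X .$$

Lemma 1.1 alone would give $Cr^k\delta^k\deg X$. The saving of $\sqrt r$ has the following consequence.

**Corollary 3.3 (Most points are good).** *There is an integer $m\le CL^C\delta$, depending only on $n$ and $\delta$, with the following property. For every probability measure $\nu$ on $X^\circ$ that vanishes on proper subvarieties, some admissible map of degree $m$ has an open set of good points of measure at least $0.99$.*

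**Proof.** Take $G$ from Lemma 2.1(a), with $m=r\delta$, and a maximal family $x_1,\dots,x_N$ as in Theorem 3.2. The closed sets $\{\angle(G,G(x_i))\le1\}$ cover all bad points. Their total measure is at most $CL^Cr^{-1/2}$, which is below $1/100$ for a suitable $r\le CL^C$. $\square$

We prove Theorem 3.2 by induction on $k$. For $k=0$ there are no bad points. Let $k\ge1$ and $N\ge1$, assume Corollary 3.3 in dimension $k-1$, and write $E_i=E_G(x_i)$.

## 3.1 Local coordinates and a barrier

Let $g$ be the map of Lemma 2.1(b), with $M\le\delta^C$ entries. In each $E_i$ choose a point $x_i'$ at which $g$ is nonzero and defines an immersion. Let $T_i\subseteq\mathbb R^M$ be the $(k+1)$-dimensional space spanned by $g$ and its derivatives along $X^\circ$ at $x_i'$.

Let $\pi=(\pi_0,\dots,\pi_k):\mathbb R^M\to\mathbb R^{k+1}$ be a standard Gaussian matrix. Its restriction to $T_i$ is a Gaussian square matrix of size $k+1$. So for each $i$, with probability at least $1/2$,
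$$\|\pi\|\le CM,\qquad\|\pi|_{T_i}\|+\|(\pi|_{T_i})^{-1}\|\le C,\qquad|\pi_0g(x_i')|\ge c\,|g(x_i')|.$$
Fix $\pi$ for which this holds for at least $N/2$ indices, and discard the other indices. Put
$$\hat g=g/\pi_0g,\qquad\varphi=(\pi_1\hat g,\dots,\pi_k\hat g),\qquad J=(\pi_0g)^{2k}\det(df_1,\dots,df_{n-k},d\varphi_1,\dots,d\varphi_k).$$
Where $P\cdot\pi_0g\cdot J\ne0$, the $\varphi_p$ are local coordinates on $X$. Let $\partial_1,\dots,\partial_k$ be the dual vector fields, and set
$$F_0=\varphi_1^2+\hat g\cdot\hat g+\sum_{p}\frac{\partial_p\hat g\cdot\partial_p\hat g}{\hat g\cdot\hat g}.$$
At $x_i'$, the vectors $\hat g$ and $\partial_p\hat g$ lie in $T_i$. Their images under $\pi$ are $(1,\varphi)$ and standard basis vectors. Hence $c\le|\hat g|\le C$ and $|\partial_p\hat g|\le C$ there, and $F_0(x_i')<C_0$ for a constant $C_0$ depending only on $n$.

Put $C_1=\sqrt{k(C_0+1)}$. Choose a set $\Lambda$ of at most $C$ real numbers, containing no $\varphi_1(x_i')$, that meets every subinterval of $[-C_1,C_1]$ of length $1/(10C_1)$. Define
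$$\Delta=P\cdot\pi_0g\cdot J\cdot(g\cdot g)\prod_{\lambda\in\Lambda}(\pi_1g-\lambda\pi_0g),\qquad F=F_0+\varepsilon(\Delta^{-2}+x\cdot x),$$
with $\varepsilon>0$ so small that $F(x_i')<C_0$ for all remaining $i$. The function $F$ is regular on $X'=X\setminus\{\Delta=0\}$. It is the quotient of a real polynomial by a power of $\Delta$, both of degree at most $C\delta$. Choose a regular value $\tau\in(C_0,C_0+1)$ of $F$, and let
$$Z=\{x\in X':F(x)=\tau\},\qquad\Omega=\{x\in X'\cap\mathbb R^n:F(x)\le\tau\}.$$

The set $\Omega$ is a compact subset of $X^\circ$. The variety $Z$ is smooth of dimension $k-1$, and $\deg Z\le C\delta\deg X$. The vector $\xi=(\partial_1F,\dots,\partial_kF)$ does not vanish on $Z$.

Let $Z_j$ be the components of $Z$ that have real points. They are disjoint. Each $(\overline{Z_j},\Delta)$ is a patch of dimension $k-1$ and complexity $C\delta$, with $Z_j^\circ=Z_j\cap\mathbb R^n$.

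Points of different $E_i$ have $G$-angles at least $1/2$. By Lemma 1.1 and (1), at most $Cr^{k-1}\delta^k\deg X$ of the $E_i$ meet $Z$. We may assume that this number is less than $N/4$, since otherwise the theorem holds.

This leaves a set $\mathcal I$ of at least $N/4$ indices for which $E_i$ meets $\Omega$ but not $Z$. By connectedness, $E_i\subseteq\Omega\setminus Z$ for $i\in\mathcal I$. Since $x_i$ is bad, such an $E_i$ is not null-homotopic in $X^\circ$.

## 3.2 Shadows

Let $x\in\Omega\setminus Z$ and $\theta\in[0,1]^{k-1}$. Follow the vector field $\partial_1+\sum_{p\ge2}\theta_p\partial_p$ from $x$. Since $\varphi_1$ increases at unit speed and $\Omega$ is compact, the trajectory reaches $Z$. The first point $\sigma_\theta(x)$ at which it does so is the *shadow* of $x$, and $(x,\sigma_\theta(x))$ is a *shadow pair*.

On $X'\times Z$ define
$$s=\hat g(x)\wedge\hat g(y),\qquad a=\varphi(y)-\varphi(x),\qquad\gamma=\angle(g(x),g(y)).$$
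We have $a_p=(\pi_0\wedge\pi_p)(s)$. So $a$ is a linear function of $s$, of norm at most $\delta^C$.

Between $x$ and its shadow, $\varphi_1$ stays in $[-C_1,C_1]\setminus\Lambda$. The time $t$ taken is therefore at most $1/(10C_1)$. Since $F_0\le C_0+1$ on $\Omega$, the point $[g]$ moves at speed at most $C_1$, and $|\hat g|\le C$. Finally, $a=t\ell_\theta$. Every shadow pair thus satisfies
$$\gamma\le1/10,\qquad|a|\ge\eta|s|.\tag{2}$$
Here $\eta=\delta^{-C}\le1/(2\sqrt k)$ is fixed small enough for (2) and for condition (T2) below.

Choose $i\in\mathcal I$ uniformly, then $x\in E_i$ according to an absolutely continuous probability measure, and independently $\theta\in[0,1]^{k-1}$ uniformly. The law of $\sigma_\theta(x)$ vanishes on proper subvarieties of each $Z_j$. Indeed, for fixed $x$, the directions of $\varphi(y)-\varphi(x)$ with $y$ in such a subvariety form a set of dimension at most $k-2$.

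Apply Corollary 3.3 to this law conditioned on $Z_j$. It gives an admissible map $G_j$ on $Z_j$ of degree at most $CL^C\delta$. If $Z_j$ has probability zero, let $G_j$ be any admissible map of degree $1$.

Let $W_j$ be the closure, in a product of projective spaces, of the set of points
$$\big(x,\,[a],\,[s],\,[g(x)],\,[g(y)],\,[G_j(y)],\,[\xi(y)]\big),$$
where $(x,y)\in X'\times Z_j$ and $a\ne0$. We call these points *ordinary* and identify them with the pairs $(x,y)$. The variety $W_j$ is irreducible of dimension $2k-1$.

Let $\overline X$ be the projective closure of $X$. The first two coordinates define a morphism $W_j\to\overline X\times\mathbb P^{k-1}$. It is surjective, because $\varphi(Z_j)$ is dense in a hypersurface of $\mathbb C^k$. Source and target have the same dimension, so the fibres outside a proper subvariety contain only ordinary points.

Call $(x,\theta)$ *typical* if:

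- **(T1)** for each $j$, all points of $W_j$ over $(x,[\ell_\theta])$ are ordinary;
- **(T2)** each of these points $(x,y)$ satisfies $|\xi(y)\cdot\ell_\theta|\ge\eta|\xi(y)|$;
- **(T3)** $\sigma_\theta(x)$ is good for the map $G_j$ of the component containing it.

Condition (T1) holds almost surely, and (T3) with probability at least $0.99$. So does (T2), by Lemma 1.4 applied to the closure of $\varphi(Z)-\varphi(x)$. This hypersurface has degree at most $\delta^C$ and almost surely misses $0$. Hence $(x,\theta)$ is typical with probability at least $0.9$.

## 3.3 A bad ball produces a long connected set

On $W_j$ define
$$U=(a,\ \eta s),\qquad V=(\xi\cdot a,\ \eta^3\,\xi\otimes s),\qquad\Phi=g(x)\otimes g(y)\otimes G_j(y)\otimes U\otimes V,$$
where $a$ is regarded as a linear function of $s$. The vectors $U$ and $V$ are injective linear images of $s$ and $\xi\otimes s$. So $\Phi$ is a morphism from $W_j$ to a projective space.

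Let $z_0\in W_j$ be a shadow pair, and let $z\in W_j$ lie over the direction $[\ell_\theta]$. Then
$$\angle(\Phi(z_0),\Phi(z))<1/10\quad\Longrightarrow\quad\gamma<3/10\ \text{ and }\ |a_1|\ge\eta^2|s|\ \text{ at }z.\tag{3}$$
The first inequality follows from (2). For the second, (2) says that $U(z_0)$ makes an angle at least $\pi/4$ with the subspace where the first block vanishes. So $|a|\ge\eta|s|/2$ at $z$, and $a=a_1\ell_\theta$ there.

**Lemma 3.4 (Long connected sets).** *Let $i\in\mathcal I$ and $x\in E_i$, and let $(x,\theta)$ be typical. Then some $W_j$ contains a connected set $\Gamma$ lying over $E_i\times\{[\ell_\theta]\}$, with a shadow pair $z_0\in\Gamma$ and a point $z\in\Gamma$ such that $\angle(\Phi(z_0),\Phi(z))\ge1/10$.*

**Proof.** Suppose not. Take any $x'\in E_i$, and let $z_0=(x',\sigma_\theta(x'))\in W_j$. By Lemma 1.5, the component of $z_0$ in the preimage of $E_i\times\{[\ell_\theta]\}$ contains a point $z$ over $(x,[\ell_\theta])$. By assumption, $\angle(\Phi(z_0),\Phi(z))<1/10$.

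By (T1), (T2) and (3), we have $|\xi\cdot a|\ge\eta^3|\xi||s|$ at $z$. So $V(z)$ makes an angle at least $\pi/4$ with the hyperplane where the first coordinate vanishes. Hence $V(z_0)$ is not in that hyperplane, that is, $\xi\cdot\ell_\theta\ne0$ at $\sigma_\theta(x')$.

Thus every trajectory starting in $E_i$ is transversal to $Z$ when it first reaches it. The hitting time and $\sigma_\theta$ are therefore continuous on $E_i$. The flow is a homotopy in $\Omega$ from the inclusion of $E_i$ to $\sigma_\theta$.

The graph of $\sigma_\theta|_{E_i}$ is now a connected set of shadow pairs in a single $W_j$. Applying the assumption to it gives
$$\angle\big(G_j(\sigma_\theta(x')),G_j(\sigma_\theta(x))\big)<1/10\qquad\text{for all }x'\in E_i.$$
So $\sigma_\theta(E_i)\subseteq E_{G_j}(\sigma_\theta(x))$. By (T3), this set is null-homotopic in $Z_j^\circ\subseteq X^\circ$. Hence $E_i$ is null-homotopic in $X^\circ$, a contradiction. $\square$

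## 3.4 Proof of Theorem 3.2

We collect many separated points from Lemma 3.4 and compare their number with a volume. For $2\le p\le k$ put
$$B_p=\Big(\big((a_1+\mathrm ia_p)^q(a_1-\mathrm ia_p)^{r-q}\big)_{0\le q\le r},\ (\eta^2s)^{\otimes r}\Big),$$
and let
$$\Psi=G(x)\otimes\Phi^{\otimes r}\otimes B_2\otimes\dots\otimes B_k .$$
This map is generically injective, and is defined at all points of $W_j$ lying over $X$.

**The separated points.** For at least half of the $i\in\mathcal I$, the set of $\theta$ for which some $(x,\theta)$ with $x\in E_i$ is typical has measure at least $1/2$. In this set choose at least $cr^{k-1}$ values of $\theta$, any two of which differ by at least $8/r$ in some coordinate.

For each chosen $(i,\theta)$, take $\Gamma$ and $z_0$ from Lemma 3.4. For each integer $0\le q<\sqrt r/10$, choose a point of $\Gamma$ whose $\Phi$-angle from $z_0$ is $q/\sqrt r$. This gives at least $cNr^{k-1/2}$ points, all satisfying the conclusions of (3).

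Any two of them in the same $W_j$ have $\Psi$-angle at least $1/2$:

- If they come from different indices $i$, the factor $G$ separates them.
- If they come from the same $(i,\theta)$, the factor $\Phi^{\otimes r}$ does, since $\cos^r(1/\sqrt r)\le e^{-1/2}$.
- Otherwise $|\theta_p-\theta_p'|\ge8/r$ for some $p$. By (3), $B_p$ is proportional to $(1,\zeta,\dots,\zeta^r,v)$, where $\zeta=(1+\mathrm i\theta_p)/(1-\mathrm i\theta_p)$ and $|v|\le1$. We have $|\zeta|=1$ and $|\zeta-\zeta'|\ge8/r$. Summing the geometric series, the cosine of the angle is at most $(r/4+1)/(r+1)\le1/2$.

Within $\Psi$-angle $1/10$ of these points we have $\gamma<1/2$. Lemma 1.1 therefore gives
$$Nr^{k-1/2}\le C\sum_j\int_{(X\times Z_j)\cap\{\gamma<1/2\}}\omega_\Psi^{2k-1}.\tag{4}$$

**The volume.** Since $\eta=\delta^{-C}$ and $|a|\le\delta^C|s|$, the quantities
$$\log\frac{|U|}{|s|},\qquad\log\frac{|V|}{|\xi||s|},\qquad\frac1r\log\frac{|B_p|}{|s|^r}$$
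are bounded in absolute value by $CL$. They are smooth functions of $[s]$ and $[\xi]$. The total degree of $\Psi$ in $s$ is $(k+1)r$, and
$$dd^c\log|s|^2=\omega_g(x)+\omega_g(y)+dd^c\rho,\qquad \rho=\log\sin^2\gamma.$$

Pass to smooth projective models of $X$ and $Z_j$ on which $g$, $G$, $G_j$ and $\xi$ define morphisms. On $\{\gamma>0\}$ we obtain
$$\frac{\omega_\Psi}{(k+1)r}=\alpha+\beta+dd^c(\rho+b),\qquad|b|\le CL,$$
where
$$\alpha=\omega_g+\frac{\omega_g+\omega_G/r}{k+1}\ \text{ on }X,\qquad\beta=\omega_g+\frac{\omega_g+\omega_{G_j}+\omega_\xi}{k+1}\ \text{ on }Z_j.$$

By the choice of $g$, we have $\int_{\gamma(\cdot,y)\le1}\alpha^k\le C$ for every $y$. By (1), we have $\int_{Z_j}\beta^{k-1}\le CL^C\delta^{k-1}\deg Z_j$. Lemma 2.2 bounds the right side of (4) by
$$CL^Cr^{2k-1}\delta^{k-1}\deg Z\le CL^Cr^{2k-1}\delta^k\deg X .$$
Dividing by $r^{k-1/2}$ proves the theorem. $\square$

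# 4. Small complexes and torsion

Corollary 3.3 concerns most points for a given measure. We pass to all points by a minimax argument, obtain covers by polynomial partitioning, and then deduce the main theorems.

## 4.1 Partitioning

Let $\lambda$ be a probability measure on the nonzero real polynomials of degree at most $m$. For an open set $E\subseteq\mathbb R^n$, let $|E|_\lambda$ be the probability that the polynomial has a zero in $E$.

The next lemma is Guth's partitioning theorem for varieties [Gu]. We repeat his argument because we need its dependence on $m$.

**Lemma 4.1 (Partitioning).** *For $0<\varepsilon<1$ there is a nonzero real polynomial $Q$ of degree at most $Cm/\varepsilon$ such that $|E|_\lambda\le\varepsilon$ for every component $E$ of $\{Q\ne0\}$.*

**Proof.** We use two published results.

- [Gu, Theorem 1.2]. Let $\mathcal S=\prod_{j=1}^qS^{2^{j-1}}$. For $0\ne v\in\{0,1\}^q$, let $F_v:\mathcal S\to\mathbb R$ be continuous. Suppose that the antipodal map of the $j$-th factor multiplies $F_v$ by $(-1)^{v_j}$. Then the $F_v$ have a common zero.
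- [BB, Theorem 1.1]. If $\deg Q\le d$ and $d\ge m$, the zero set of a nonzero polynomial of degree at most $m$ meets at most $Cmd^{n-1}$ components of $\{Q\ne0\}$.

Realize the $j$-th factor of $\mathcal S$ as the unit sphere in a space of polynomials $Q_j$ of degree at most $C2^{j/n}$. Then $Q=\prod Q_j$ has degree at most $d=C2^{q/n}$. For $w\in\{\pm1\}^q$ let $O_w=\{w_jQ_j>0\text{ for all }j\}$, and put
$$I_w^t=\int\min\Big(1,\ t\max_{f(x)=0,\ |x|\le t}\big(\min_jw_jQ_j(x)\big)^+\Big)\,d\lambda(f),$$
an empty maximum being $0$. This is a continuous function on $\mathcal S$, and it increases to $|O_w|_\lambda$ as $t\to\infty$.

Apply the first result to $F_v=\sum_wI_w^t\prod_jw_j^{v_j}$. It gives a point of $\mathcal S$ at which all the $I_w^t$ are equal. By the second result, their common value is at most $Cmd^{n-1}2^{-q}$. This is at most $\varepsilon$ for a suitable $q$ with $m\le d\le Cm/\varepsilon$. By monotonicity in $t$, any limit of these points as $t\to\infty$ satisfies $|O_w|_\lambda\le\varepsilon$ for all $w$. $\square$

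## 4.2 Refining a cover

**Definition 4.2 (System).** A *system of degree $D$* is a family $P_0,\dots,P_n$ of nonzero real polynomials of degree at most $D$ with no common real zero. Its *cells* are the connected components of the $n+1$ sets $\{P_i\ne0\}\subseteq\mathbb R^n$.

**Proposition 4.3 (Refinement).** *Let $S\subseteq\mathbb R^n$ be compact, and let $\mathcal P$ be a system of degree $D\ge3$. There is a system $\mathcal Q$ of degree at most $CD(\log D)^C$ with the following property. Every connected union of at most $n+2$ cells of $\mathcal Q$ that meets $S$ is contained in a cell of $\mathcal P$, and is null-homotopic in that cell.*

**Proof.** Put $\tilde P_i=P_i^2-t(1+x\cdot x)^{D+1}$, with $t>0$ so small that the bounded open sets $\Omega_i=\{\tilde P_i>0\}$ cover $S$. Choose $\varepsilon>0$ such that they cover the $\varepsilon$-neighbourhood of $S$, and such that $P_i$ has no zero within distance $\varepsilon$ of $\Omega_i$.

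Let $m$ be given by Corollary 3.3 for $\delta=2D+2$. For an admissible map $G$ of degree $m$ on $\mathbb C^n$, let $B_G(x)$ be the component of $x$ in $\{x'\in\mathbb R^n:\angle(G(x'),G(x))<1/8\}$. Let $O(G)$ be the interior of the set of $x$ for which $B_G(x)$ is contained, and null-homotopic, in a cell of $\mathcal P$. Put $\kappa=1/(2n+2)$.

**Step one:** *every probability measure $\nu$ on $S$ satisfies $\nu(O(G))>\kappa$ for some $G$.*

Let $\nu'$ be the law of $x+u$, where $x$ has law $\nu$ and $u$ is independent and uniform in the ball of radius $\varepsilon$. Some $\Omega_i$ has $\nu'$-measure at least $1/(n+1)$. Apply Corollary 3.3 to the patch $(\mathbb C^n,\tilde P_i)$ and to $\nu'$ conditioned on $\Omega_i$. We get a map $G_0$ and an open set $O\subseteq\Omega_i$ of good points with $\nu'(O)>\kappa$. Fix $u$ with $\nu(O-u)>\kappa$, and put $G=G_0(\cdot+u)$.

For $x\in O$, the set $E_{G_0}(x)$ is null-homotopic in $\Omega_i$. It is also relatively compact there, so it is a whole component of the corresponding ball in $\mathbb R^n$. It therefore contains $B_{G_0}(x)$. Since $P_i$ has no zero on $\Omega_i-u$, we get $O-u\subseteq O(G)$.

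**Step two:** *there is a random $G$, taking finitely many values, such that each $x\in S$ lies in $O(G)$ with probability greater than $\kappa$.*

Consider the convex hull of the continuous functions on $S$ that lie between $0$ and the indicator function of some $O(G)$. Suppose that none of its members exceeds $\kappa$ everywhere. The Hahn–Banach theorem then gives a probability measure on $S$ for which all of them have integral at most $\kappa$. This contradicts step one.

**Step three:** *construction of $\mathcal Q$.*

Let $\lambda$ be the law of $w\cdot G$, where $w$ is an independent standard Gaussian vector. Since $G$ is a basis, $\lambda$ has a density on the polynomials of degree at most $m$. Take $Q$ from Lemma 4.1 with a small constant $\varepsilon_0$.

Let $\mathcal Q$ consist of $n+1$ generic small translates of $Q$. They have no common zero, since each new translate lowers the dimension of the intersection. Small translations change $\lambda$ little in total variation. We may therefore assume that $|E|_\lambda\le2\varepsilon_0$ for all cells $E$ of $\mathcal Q$.

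Now let $E$ be a connected union of at most $n+2$ cells, and let $x\in E\cap S$. If $E\not\subseteq B_G(x)$, then $E$ contains a point whose $G$-angle from $x$ is at least $1/8$. In that case $w\cdot G$ changes sign on $E$ with probability at least $1/(8\pi)$. Hence
$$\Pr\big(E\not\subseteq B_G(x)\big)\le8\pi|E|_\lambda\le16\pi(n+2)\varepsilon_0<\kappa$$
for small $\varepsilon_0$. So some $G$ satisfies both $x\in O(G)$ and $E\subseteq B_G(x)$. $\square$

## 4.3 Proof of Theorem A

**Reduction to a compact set.** By Gabrielov and Vorobjov [GV, Lemma 1.9 and Theorem 1.10], $S$ is homotopy equivalent to a compact set defined by non-strict inequalities without negations. The polynomials used are $4(n+1)$ shifts by constants of each original polynomial, and $n+1$ quadratic polynomials that confine the set to a ball. Replacing $D$ by $CD$, we assume that $S$ has this form, with atoms $p\ge0$.

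Let $S^u$ be obtained by replacing each atom by $p\ge-u$. These compact sets decrease to $S$ as $u$ decreases to $0$, and $S$ is a neighbourhood retract. So there is a retraction $S^{u}\to S$ for some $u>0$.

For generic $u_0,\dots,u_n\in(0,u)$, the polynomials $\prod_p(p+u_j)$ have no common zero, because the image of a polynomial map $\mathbb R^n\to\mathbb R^{n+1}$ has measure zero. They form a system $\mathcal P_0$ of degree $D$. Each of its cells that meets $S$ lies in $S^u$.

**The complex.** Apply Proposition 4.3 repeatedly to get systems $\mathcal P_1,\dots,\mathcal P_{2n}$. The last one has degree $m\le CD(\log D)^C$. From now on we consider only cells that meet $S$. Each cell of $\mathcal P_{i+1}$ lies in a cell of $\mathcal P_i$, so all cells lie in $S^u$.

The vertices of $K$ are the cells of $\mathcal P_{2n}$. Its simplices are the sets of cells with a common point in $S$. A point lies in at most $n+1$ cells, so $\dim K\le n$.

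The intersection of the cells of a simplex contains a component of the set where no polynomial of $\mathcal P_{2n}$ vanishes. There are at most $Cm^n$ such components [Mi, Wa], and each lies in at most $n+1$ cells. So $K$ has at most $Cm^n$ simplices.

The maps are now built by the classical extension argument for nerves.

**The map $h:K\to S^u$.** By induction on $j$, we define $h$ on each $j$-simplex $\sigma$ and choose a cell $V_\sigma$ of $\mathcal P_{2n-j}$. This cell will contain $h(\sigma)$ and the cells $V_{\sigma'}$ of all faces $\sigma'$ of $\sigma$.

For a vertex $U$, take $V_U=U$ and any point $h(U)\in U$. For $j\ge1$, the cells $V_{\sigma'}$ of the $j+1$ facets of $\sigma$ have a common point in $S$. Their union is therefore null-homotopic in a cell $V_\sigma$ of $\mathcal P_{2n-j}$. So $h$ extends from $\partial\sigma$ to a map $\sigma\to V_\sigma$.

**The map $f:S\to K$.** Triangulate $S$ so finely that the closed star of each vertex $v$ lies in a cell $U_v$ of $\mathcal P_{2n}$. Then $v\mapsto U_v$ defines a simplicial map $f$. For each simplex $\tau$ of $S$, both $\tau$ and $hf(\tau)$ lie in $V_{f(\tau)}$, and hence in a cell of $\mathcal P_n$.

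**The homotopy.** We join the inclusion of $S$ to $hf$ by a homotopy that maps $\tau\times[0,1]$ into a cell of $\mathcal P_{n-j}$, for each $j$-simplex $\tau$. For a vertex $v$, use a path in $U_v$.

For $j\ge1$, the boundary of $\tau\times[0,1]$ is already mapped into a union of at most $j+2$ cells of $\mathcal P_{n-j+1}$: one for each facet of $\tau$, and one containing $V_{f(\tau)}$. The last cell contains $\tau$, so it meets all the others. The union is thus null-homotopic in a cell of $\mathcal P_{n-j}$, and the homotopy extends.

Composing $h$ and the homotopy with the retraction $S^u\to S$ completes the proof. $\square$

## 4.4 Proof of Theorem B

By Theorem A, $H_i(S)$ is a direct summand of $H_i(K)$. We bound the torsion of $H_i(K)$ by Gabber's argument; see [Sou]. It is the torsion of the cokernel of the boundary matrix $\partial_{i+1}$. Its order therefore divides every nonzero minor whose size is the rank of that matrix. Each column has Euclidean norm $\sqrt{i+2}$. If $K$ has $N_{i+1}$ simplices of dimension $i+1$, Hadamard's inequality gives
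$$\log|\operatorname{Tors}H_i(S)|\le\tfrac12N_{i+1}\log(i+2).$$
Summing over $i$ gives the upper bound.

For the lower bound, let $n\ge4$ and fix a polyhedron $R\subseteq(-1,1)^n$ homeomorphic to the real projective plane. Let $T_d$ be the Chebyshev polynomial of degree $d$. Over $(-1,1)^n$, the map $(T_d(x_1),\dots,T_d(x_n))$ is a trivial covering with $d^n$ sheets. The preimage of $R$ has degree at most $Cd$, and its first homology group is $(\mathbb Z/2)^{d^n}$. $\square$
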